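\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\proof{\noindent {\it Proof}. }
\def\qed{\hfill Q.E.D.\medskip}

\begin{document}

\title{A DYE THEOREM FOR ACTIONS OF $\F_n$ WITH FINITE $f$-INVARIANT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2\leq n<\infty$. We prove that the free ergodic probability measure preserving actions of the free group $\F_n$ whose $f$-invariant (Bowen's entropy) is defined and finite are all orbit equivalent. In particular, every non-trivial finite-valued factor of a Bernoulli shift of $\F_n$ is orbit equivalent to the Bernoulli shift, and all these actions produce the same II$_1$ factor. The method also shows that the finite entropy Bernoulli shifts of the surface group of genus $g\geq 2$ are orbit equivalent to those of $\F_{2g-1}$.
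\end{abstract}

\begin{center} $\S $0. \end{center}

Two probability measure preserving (p.m.p.) actions of countable groups are {\it orbit equivalent} (OE) when some isomorphism of the measure spaces matches their orbits. By the theorems of Dye [Dy59] and Ornstein--Weiss [OW80], the free ergodic actions of infinite amenable groups form a single OE class. Gaboriau and Popa [GP05] showed that each free group $\F_n$, $n\geq 2$, has uncountably many classes, and this was extended to all non-amenable groups in [Io11], [Ep07].

These results tell actions apart by means of relative property (T), and they leave open whether some form of Dye's theorem survives for free groups. Few actions of $\F_n$ have been shown to be orbit equivalent to each other. Bowen proved that the Bernoulli shifts of $\F_n$ are all OE [Bo11a], and that they are stably OE for different finite ranks [Bo11b] (see also [MRV13], which treats some quotients by compact groups). The strongest result we know of is his theorem that the properly ergodic Markov chains over $\F_n$ belong to the same class [Bo18]. All these proofs start from an exact independence or Markov property. For a general action one can improve the ergodic properties within the OE class [MT17], [Wr26], but this does not identify the class.

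We show that a single numerical condition suffices. It involves the {\it $f$-invariant} of [Bo10a], the analogue for $\F_n$ of the Kolmogorov--Sinai entropy. This number is defined for actions having a generating partition of finite Shannon entropy, and it lies in $[-\infty,\infty)$. We say that an action has {\it finite $f$-invariant} if it has such a partition and $f\neq-\infty$.

\medskip
\noindent{\bf Theorem.} {\it Let $2\leq n<\infty$. Every free ergodic p.m.p. action of $\F_n$ with finite $f$-invariant is orbit equivalent to the Bernoulli shift of $\F_n$.}
\medskip

No mixing assumption is made, and the value of $f$ is irrelevant. By [Bo10b], $f$ is the exponential growth rate of the expected number of approximate models of the action on $n$ random permutations of a large finite set. So, among finite-valued processes, everything outside one OE class is superexponentially rare in such models.

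The Theorem applies to finite-valued factors of Bernoulli shifts. It thus gives, up to orbit equivalence, a version for $\F_n$ of Ornstein's theorem that factors of Bernoulli shifts are Bernoulli [Or70]. It applies as well to hidden Markov chains and to finite-valued processes weakly contained in a Bernoulli shift (Corollary~\ref{cor:examples}). The proof works for treeings other than the Cayley tree. We use this in \S 3 to show that the finite entropy Bernoulli shifts of a closed orientable surface group of genus $g\geq2$ are OE to those of $\F_{2g-1}$. That they are treeable was known from [CGMT21].

All probability spaces are standard, and null sets are ignored.

\begin{center} $\S $1. \end{center}

A countable partition is identified with the function that names its atoms. We write $H$ for Shannon entropy and $I(P;Q)=H(P)+H(Q)-H(P\vee Q)$. For an action of $\F_n=\langle s_1,\dots,s_n\rangle$ and a partition $Q$ of finite entropy, put
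$$F(Q)=H(Q)-\sum_{i=1}^n I(Q;s_iQ).$$
Bowen's theorem [Bo10a] says that $f=\inf_k F(\bigvee_{|g|\leq k}gP)$ is the same for all generating partitions $P$ of finite entropy, and that for a Bernoulli shift it is the entropy of the base. In particular,
\begin{equation}\label{eq:bowen}
F(Q)\geq f\quad\text{for every generating partition $Q$ of finite entropy.}
\end{equation}

For an ergodic relation $\cR$ and $t>0$, let $\cR^t$ be the amplification of $\cR$ to a space of measure $t$. Recall that $(\cR^s)^t\simeq\cR^{st}$. We denote by $\cB$ the orbit relation of the shift of $\F_2$ on $\{0,1\}^{\F_2}$ with the uniform product measure.

Here is the plan of the proof. After an amplification, the orbit relation is generated by an ergodic transformation $T$ and an involution $\iota$. One should picture each $T$-orbit as a line, joined by $\iota$ at each of its points to another line. A line holds some information, given by a $T$-invariant $\sigma$-algebra $\cA$. The two ends of an $\iota$-edge share a finite part $\tau$ of it. By Dye's theorem, the only OE invariant of the pair $(\cA,\tau)$ is the distribution of $\tau$.

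We enlarge $\cA$ and $\tau$ by sending messages across the $\iota$-edges. In a Bernoulli shift, the messages received along a line are conditionally independent. In general they are not, but finiteness of $f$ bounds the total entropy lost to this dependence, however many rounds of messages are sent. After finitely many rounds, the loss still to come is therefore small.

The main point (Lemma~\ref{lem:step}) is that any further exchange can then be imitated in the Bernoulli shift, with an error that depends only on the total loss. It does not depend on the number of rounds or on the size of the messages. Correcting each round separately would not give this, since the square roots of the losses would add up. Instead, each block of a line follows the true exchange until a stopping time. The blocks that have stopped send compensating messages, so that the error does not spread. A back and forth argument then gives the orbit equivalence.

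Several ingredients have antecedents. Sending a message is a variant of the splittings of partitions in [Bo10a]. Applying Dye's theorem along one free factor is the device of [GP05] and [Bo11a]. The use of an entropy deficit to bound a coupling error goes back to Ornstein [Or70] and Marton [Ma86], and our simulation is a form of rejection sampling, as used for communication protocols in [BBCR13]. The passage to the limit is an approximate intertwining in the sense of Elliott [El93].

\begin{center} $\S $2. \end{center}

By a {\it system} we mean a probability space $(Z,\lambda)$ with an ergodic invertible p.m.p. transformation $T$, a partition $Z=Z^+\sqcup Z^-$, and a p.m.p. involution $\iota$ that exchanges the halves $Z^+$ and $Z^-$.

Let $\cA$ be a $T$-invariant $\sigma$-algebra and $v$ a finite partition. We write $\cA[v]$ for the $T$-invariant $\sigma$-algebra they generate, and
$$h(v|\cA)=\inf_N \frac1N H\Big(\bigvee_{i=0}^{N-1}v\circ T^i\,\Big|\,\cA\Big)$$
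for the relative entropy. We use two standard facts (see [Do11]):
\begin{eqnarray}
&&h(v\vee w|\cA)=h(v|\cA)+h(w|\cA[v]),\label{eq:chain}\\
&&h(v|\cA)\leq H(w|\cA)\quad\text{if $v$ is $\cA[w]$-measurable.}\label{eq:KS}
\end{eqnarray}

Suppose that $\cA$ is diffuse. Let $[T]_\cA$ be the group of invertible p.m.p. maps $z\mapsto T^{m(z)}z$ with $m$ measurable for $\cA$. It is the full group of the factor of $T$ defined by $\cA$, and it carries the metric $d(U,V)=\lambda(U\neq V)$. By ergodicity it acts transitively on the sets in $\cA$ of a given measure. Dye's theorem says that, for any two such data $(T,\cA)$ and $(T',\cA')$, some isomorphism of measure algebras $\cA\to\cA'$ conjugates $[T]_\cA$ onto $[T']_{\cA'}$.

A {\it chart} of a system is a pair $(\cA,\tau)$, where $\cA$ is a diffuse $T$-invariant $\sigma$-algebra and $\tau$ is a finite $\cA$-measurable partition that refines $\{Z^+,Z^-\}$ and whose atoms are permuted by $\iota$. The chart is {\it generating} if no proper sub-$\sigma$-algebra containing $\cA$ is invariant under both $T$ and $\iota$.

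An {\it isomorphism} $j:(\cA,\tau)\to(\cA',\tau')$ between charts of two systems is an isomorphism of measure algebras $\cA\to\cA'$ that conjugates $[T]_\cA$ onto $[T']_{\cA'}$, sends $Z^+$ to $Z'^+$ and $\tau$ to $\tau'$, and satisfies $j(\iota\theta)=\iota'j(\theta)$ for all $\theta\in\tau$. We also write $j$ for the induced maps on functions and on full groups. The latter is an isometry.

Let $u$ be a finite-valued $\cA$-measurable function that is constant on one of the two halves, and put $v=u\circ\iota$. The {\it transmission} of $u$ replaces $(\cA,\tau)$ by the chart $(\cA[v],\tau\vee u\vee v)$. Its {\it loss} is
$$H(v|\tau)-h(v|\cA)\geq 0.$$
A {\it descendant} of a chart is the result of finitely many transmissions. On each atom of $\tau$ one of $u,v$ is constant, so a transmission increases $H(\tau)$ by $H(u|\tau)+H(v|\tau)=2H(v|\tau)$. By (\ref{eq:chain}), a descendant $(\tilde\cA,\tilde\tau)$ of $(\cA,\tau)$ satisfies $\tilde\cA=\cA[\tilde\tau]$ and is reached with total loss
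\begin{equation}\label{eq:total}
\tfrac12\big(H(\tilde\tau)-H(\tau)\big)-h(\tilde\tau|\cA).
\end{equation}
The {\it defect} of $(\cA,\tau)$ is the supremum of (\ref{eq:total}) over all descendants. Passing to a descendant lowers the defect by at least the total loss. Hence descendants of a chart of defect $0$ have defect $0$, and a chart of finite defect has descendants of arbitrarily small defect.

\begin{proposition}\label{prop:iso}
Suppose that each of two systems has a generating chart of finite defect. Then there is an isomorphism of probability spaces $Z\to Z'$ that conjugates $\iota$ to $\iota'$ and sends $T$-orbits onto $T'$-orbits. The equivalence relation generated by $T$ and $\iota$ is isomorphic to $\cB^2$.
\end{proposition}

We first exhibit the model system.

\begin{lemma}\label{lem:model}
Some system generating the relation $\cB^2$ has a generating chart $(\cA,\{Z^+,Z^-\})$ of defect $0$.
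\end{lemma}

\proof Let $\F_2=\langle a,b\rangle$ act on $X=\{0,1\}^{\F_2}$, and let $P$ be the coordinate at the identity. On $Z=X\times\{+,-\}$ set
$$T(x,+)=(x,-),\qquad T(x,-)=(ax,+),\qquad \iota(x,+)=(bx,-).$$
Let $\cA$ be generated by the sign and the partitions $a^iP$, $i\in\Z$. This gives a generating chart.

In a descendant, $\tilde\tau$ consists of a partition $\tau^+$ of $X$ on $Z^+$ and the partition $\tau^-=b\tau^+$ on $Z^-$. Put $R=P\vee\tau^+\vee\tau^-$. Since $T^2$ acts as $a$ on each half, the total loss (\ref{eq:total}) equals
$$\tfrac12\big(H(\tau^+)-h(a,R)+\log2\big),$$
where $h(a,R)$ is the entropy of the process defined by $a$ and $R$. The partition $R_L=\bigvee_{0\leq i<L}a^iR$ is generating, and both $R_L$ and $bR_L$ refine $\tau^-$. So (\ref{eq:bowen}) gives
$$\log 2\leq F(R_L)\leq H(R_L|aR_L)-H(\tau^+).$$
The right side tends to $h(a,R)-H(\tau^+)$. The total loss is thus $0$. \qed

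\begin{lemma}\label{lem:step}
For every $\varepsilon>0$ there is $\delta(\varepsilon)>0$ with the following property. Let $j:(\cA,\tau)\to(\cA',\tau')$ be an isomorphism from a chart of defect at most $\delta(\varepsilon)$ onto a chart of defect $0$. Let $U\in[T]_\cA$ be aperiodic, and let $Q$ be a finite $\cA$-measurable partition. Then every descendant of $(\cA,\tau)$ has an isomorphism $\tilde j$ onto a descendant of $(\cA',\tau')$ such that
$$d(\tilde j(U),j(U))\leq\varepsilon,\qquad \lambda'\big(\tilde j(Q)\neq j(Q)\big)\leq\varepsilon .$$
\end{lemma}

\proof Fix an integer $N\geq 8/\varepsilon$, and choose $\delta=\delta(\varepsilon)$ with $4\sqrt{N\delta}\leq\varepsilon/2$. By Rokhlin's lemma there is $V\in[T]_\cA$ with all orbits of size $N$ and $d(U,V)\leq2/N$. Let $B\in\cA$ be a fundamental domain for $V$, and put $V'=j(V)$, $B'=j(B)$. Let the given descendant be obtained by transmitting $u_1,\dots,u_L$. Write $v_t=u_t\circ\iota$, and let $(\cA_t,\tau_t)$, $0\leq t\leq L$, be the successive charts. We regard $\tau_t$ as the function $(\tau_{t-1},u_t,v_t)$.

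\smallskip
{\it Step 1. Two laws for the history of a block.} On $B$, with the probability measure $N\lambda$, consider the following vectors indexed by $0\leq i<N$:
$$\omega_0(z)=\big((Q\vee\tau)(V^iz)\big)_i,\qquad \mathbf u_t(z)=\big(u_t(V^iz)\big)_i,\qquad \mathbf v_t(z)=\big(v_t(V^iz)\big)_i .$$
The {\it history} $\omega_t=(\omega_{t-1},\mathbf u_t,\mathbf v_t)$ is $\cA_t$-measurable, and it determines $\theta_{t,i}=\tau_t(V^iz)$ for all $i$. Let $\pi$ be the law of $\omega_L$ and $\pi_t$ that of $\omega_t$. Let $\kappa_t(\,\cdot\,|\theta)$ be the conditional law, on $Z$, of $v_t$ given $\tau_{t-1}=\theta$.

Define a second law $\rho$ on histories, with marginals $\rho_t$, as follows. Under $\rho$, the law of $\omega_0$ and the conditional law of $\mathbf u_t$ given $\omega_{t-1}$ are the same as under $\pi$. The conditional law of $\mathbf v_t$ given $(\omega_{t-1},\mathbf u_t)$ is the product $\bigotimes_i\kappa_t(\,\cdot\,|\theta_{t-1,i})$. A history of $\pi$-probability zero is continued arbitrarily.

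Then $\pi\ll\rho$. Since the sets $V^iB$ partition $Z$, the Kullback--Leibler divergence is
$$D(\pi\|\rho)=\sum_{t=1}^L\big(N\,H(v_t|\tau_{t-1})-H_B(\mathbf v_t|\omega_{t-1},\mathbf u_t)\big),$$
where $H_B$ denotes entropy on $(B,N\lambda)$. Let $w$ be equal to $\mathbf v_t$ on $B$ and constant elsewhere. Then $v_t$ is $\cA_{t-1}[w]$-measurable, while $\omega_{t-1}$ and $\mathbf u_t$ are $\cA_{t-1}$-measurable. By (\ref{eq:KS}),
$$H_B(\mathbf v_t|\omega_{t-1},\mathbf u_t)\geq H_B(\mathbf v_t|\cA_{t-1})=N\,H(w|\cA_{t-1})\geq N\,h(v_t|\cA_{t-1}).$$
So $D(\pi\|\rho)$ is at most $N$ times the total loss, and $D(\pi\|\rho)\leq N\delta$.

\smallskip
{\it Step 2. Stopping.} Under $\rho$, the ratios $M_t=\pi_t/\rho_t$ form a martingale with $M_0=1$. Define measures on histories by
$$\alpha_t=\rho_t\cdot\min_{0\leq r\leq t}M_r .$$
Then $\alpha_t\leq\pi_t$. The sequence $(1-\sqrt{M_t})_+$ is a submartingale. We apply Doob's $L^2$ inequality and the standard bound $\sum(\sqrt\pi-\sqrt\rho)^2\leq D(\pi\|\rho)$. For the total mass $|\alpha_L|$ this gives
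\begin{equation}\label{eq:mass}
1-|\alpha_L|\leq 2\,\mathbb E_\rho\max_t(1-\sqrt{M_t})_+\leq4\,\|1-\sqrt{M_L}\|_{L^2(\rho)}\leq4\sqrt{N\delta}\leq\varepsilon/2 .
\end{equation}

\smallskip
{\it Step 3. Simulation in $Z'$.} Starting from $(\cA'_0,\tau'_0)=(\cA',j(\tau))$, we choose functions $u'_1,\dots,u'_L$ to transmit. They give $v'_t=u'_t\circ\iota'$, charts $(\cA'_t,\tau'_t)$, and histories $\omega'_t$ on $B'$, read along $V'$ and beginning with $\omega'_0=j(\omega_0)$. We also choose sets $B'=G_0\supset G_1\supset\dots\supset G_L$ with $G_t\in\cA'_t$. The requirements are:

\smallskip
(a) $\tau'_t$ has the same law as $\tau_t$, and $\iota'$ acts on its values as $\iota$ does;

(b) $N\lambda'(G_t\cap\{\omega'_t=\omega\})=\alpha_t(\omega)$ for every $\omega$.

\smallskip
\noindent They hold for $t=0$. Assume that they hold for $t-1$.

Since $\cA'_{t-1}$ is diffuse, we can cut each set $G_{t-1}\cap\{\omega'_{t-1}=\omega\}$ into $\cA'_{t-1}$-measurable pieces indexed by the values $\mathbf u$ of $\mathbf u_t$, in the proportions $\pi(\mathbf u_t=\mathbf u\,|\,\omega_{t-1}=\omega)$. For $z$ in the piece of index $\mathbf u$, let $u'_t(V'^iz)$ be the $i$-th entry of $\mathbf u$. This defines $u'_t$ on the $V'$-saturation of $G_{t-1}$.

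Because $\alpha_{t-1}\leq\pi_{t-1}$, the part of this saturation where $(\tau'_{t-1},u'_t)=(\theta,y)$ has measure at most $\lambda(\tau_{t-1}=\theta,\,u_t=y)$. By (a), we can therefore extend $u'_t$ to the rest of $Z'$, measurably for $\cA'_{t-1}$, so that $(\tau'_{t-1},u'_t)$ has exactly the law of $(\tau_{t-1},u_t)$. In particular $u'_t$ is constant on one half, and it can be transmitted. Applying the involutions, we see that $(\tau'_{t-1},v'_t)$ has the law of $(\tau_{t-1},v_t)$. On each half one of $u_t,v_t$ is constant, so (a) follows for $t$.

The transmission of $u'_t$ has loss $0$. Hence, for all $p\geq1$,
$$H\Big(\bigvee_{i=0}^{p-1}v'_t\circ T'^i\,\Big|\,\cA'_{t-1}\Big)=p\,H(v'_t|\cA'_{t-1})=p\,H(v'_t|\tau'_{t-1}).$$
This says that, given $\cA'_{t-1}$, the variables $v'_t\circ T'^i$, $i\in\Z$, are independent with laws $\kappa_t(\,\cdot\,|\tau'_{t-1}\circ T'^i)$. The points $V'^iz$, $0\leq i<N$, are of the form $T'^{m_i(z)}z$ with distinct $\cA'$-measurable exponents. So the values of $v'_t$ on a block have the conditional product law that was used to define $\rho$.

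Consequently the image of $N\lambda'|_{G_{t-1}}$ under $\omega'_t$ is $\rho_t\cdot\min_{r\leq t-1}M_r$. This measure dominates $\alpha_t$, and we choose $G_t\subset G_{t-1}$ in $\cA'_t$ so that (b) holds.

\smallskip
{\it Step 4. The isomorphism.} As $\alpha_L\leq\pi$, there is $G\subset B$ in $\cA_L$ with $N\lambda(G\cap\{\omega_L=\omega\})=\alpha_L(\omega)$ for all $\omega$. Use Dye's theorem to identify the factors given by $\cA_L$ and $\cA'_L$, together with their orbit relations.

For each $\omega$, choose a partial isomorphism of this relation from $G\cap\{\omega_L=\omega\}$ onto $G_L\cap\{\omega'_L=\omega\}$. Let $\psi$ be their union, extended by $\psi(V^iz)=V'^i\psi(z)$. It maps the $V$-saturation of $G$ onto the $V'$-saturation of $G_L$, and there it carries $V$, $Q$, $\tau_L$ to $V'$, $j(Q)$, $\tau'_L$. By (a), what remains of each atom of $\tau_L$ has the same measure as what remains of the corresponding atom of $\tau'_L$. So $\psi$ extends to an element of the full group that carries $\tau_L$ to $\tau'_L$.

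We obtain an isomorphism of charts $\tilde j$. By (\ref{eq:mass}), both $\tilde j(V)=j(V)$ and $\tilde j(Q)=j(Q)$ hold outside a set of measure at most $\varepsilon/2$. Finally, $d(\tilde j(U),j(U))\leq4/N+\varepsilon/2\leq\varepsilon$. \qed

\noindent{\it Proof of Proposition~\ref{prop:iso}}. We may assume that $Z'$ is the system of Lemma~\ref{lem:model}. We construct numbers $0<\varepsilon_k\leq2^{-k}$ and isomorphisms $j_k:(\cA_k,\tau_k)\to(\cA'_k,\tau'_k)$ of generating charts. Each chart is a descendant of the preceding one, $(\cA_k,\tau_k)$ has defect at most $\delta(\varepsilon_k)$, and $(\cA'_k,\tau'_k)$ has defect $0$. Once $\cA_k$ and $\cA'_k$ are constructed, we fix dense sequences $(A_{k,i})_i$ and $(A'_{k,i})_i$ in them.

Let $\varepsilon_0=1$, and let $(\cA_0,\tau_0)$ be a generating chart of defect at most $\delta(1)$. In $Z'$, transmit a function whose law on $Z'^+$ is that of $\tau_0$ on $Z^+$. The resulting partition $\tau'_0$ is a copy of $\tau_0$, and Dye's theorem provides $j_0$.

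Suppose that stage $k$ is complete. If $k$ is even, put $U_k=T$ and write $j_k(T)=T'^{\,m_k}$, with $m_k$ measurable for $\cA'_k$. If $k$ is odd, put $U_k=j_k^{-1}(T')$ and write $U_k=T^{m_k}$, with $m_k$ measurable for $\cA_k$. Choose $K_k$ such that $\{|m_k|>K_k\}$ has measure at most $2^{-k}$. Let $\bar m_k$ be the finite partition formed by this set and the other level sets of $m_k$, and put
$$\varepsilon_{k+1}=2^{-k-1}/(2K_k+1).$$

Let $Q_k\subset\cA_k$ be a finite partition for which the sets $A_{l,i}$ and $j_k^{-1}(A'_{l,i})$, $l,i\leq k$, are measurable. We also require that it refine $\bar m_{k-1}$ if $k$ is odd, and $j_k^{-1}(\bar m_{k-1})$ if $k>0$ is even. Transmit $Q_k$ from each of the two halves in turn. Then continue to a descendant $(\cA_{k+1},\tau_{k+1})$ of defect at most $\delta(\varepsilon_{k+1})$. Lemma~\ref{lem:step}, applied to $\varepsilon_k$, $U_k$ and $Q_k$, gives $j_{k+1}$.

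Since $\sum\varepsilon_k<\infty$, the maps $j_k$ converge on each $A_{l,i}$, and the maps $j_k^{-1}$ converge on each $A'_{l,i}$. As they are isometries, their limits define mutually inverse isomorphisms $j$, $j^{-1}$ between $\cA_\infty=\bigvee\cA_k$ and $\cA'_\infty=\bigvee\cA'_k$.

Because $\tau_{k+1}$ refines $Q_k$, we have $\cA_\infty=\bigvee\tau_k$. This $\sigma$-algebra is invariant under $T$ and $\iota$, so it is the whole $\sigma$-algebra of $Z$. For $\theta\in\tau_l$ and $k\geq l$ we have $j_k(\iota\theta)=\iota'j_k(\theta)$, whence $j\iota=\iota'j$. Thus $\cA'_\infty$ is invariant under $\iota'$ as well as $T'$, and it is the whole $\sigma$-algebra of $Z'$.

It remains to compare the orbits of $T$ and $T'$. Let $k$ be even and $W=j_k(T)=T'^{\,m_k}$. The maps $j_{k+1}^{-1}$ and $j_{k+2}^{-1}$ agree up to $\varepsilon_{k+1}$ on $T'$ and on $\bar m_k$. Therefore
$$d\big(j_{k+1}^{-1}(W),j_{k+2}^{-1}(W)\big)\leq2^{-k}+(2K_k+1)\varepsilon_{k+1}\leq2\cdot2^{-k}.$$
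Also $d(T,j_{k+1}^{-1}(W))=d(j_{k+1}(T),j_k(T))\leq2^{-k}$. Adding the two estimates and applying $j_{k+2}$, we get
$$d(j_{k+2}(T),j_k(T))\leq3\cdot2^{-k}.$$
So $j_{2k}(T)$ converges in the full group of $T'$. Its limit is $jTj^{-1}$, since $j_k(TA)=j_k(T)j_k(A)$ for $A\in\cA_k$. The same argument with odd $k$ shows that $j^{-1}T'j$ belongs to the full group of $T$. \qed

We now produce charts of finite defect, in enough generality for \S 3. Let $\Gamma$ be a torsion-free group with a finite generating set $S=S^+\sqcup(S^+)^{-1}$. Let $\Gamma$ act freely and ergodically on $(X,\mu)$, with orbit relation $\cR$. Let $\cT$ be a treeing of $\cR$ whose edges are of the form $\{x,sx\}$, $s\in S$. Put $X_s=\{x:\{x,sx\}\in\cT\}$, so that $C=\frac12\sum_{s\in S}\mu(X_s)$ is the cost of $\cT$ [Ga00]. For a partition $Q$ of finite entropy, set
\begin{eqnarray*}
H_s(Q)&=&-\sum_{q\in Q}\mu(q\cap X_s)\log\mu(q\cap X_s),\\
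I_s(Q)&=&H_s(Q)+H_s(Q\circ s)-H_s(Q\vee Q\circ s),\\
F_\cT(Q)&=&H(Q)-\frac12\sum_{s\in S}I_s(Q)\ =\ H(Q)-\sum_{s\in S^+}I_s(Q).
\end{eqnarray*}
For the standard treeing of an action of $\F_n$, we have $F_\cT=F$ and $C=n$.

\begin{proposition}\label{prop:defect}
Assume that $C>1$, that the action has a generating partition of finite entropy, and that $F_\cT$ is bounded below on the set of such partitions. Then $\cR^{C-1}\simeq\cB$.
\end{proposition}

\proof {\it Step 1. The system.} By a theorem of Tucker-Drob, every ergodic locally countable p.m.p. graph has an ergodic hyperfinite spanning subgraph (see [MT17], [Ts22]). Let $\cH\subset\cT$ be such a subgraph. It is a treeing of an aperiodic hyperfinite relation, so its cost is $1$ [Ga00].

Write $\cH$ as an increasing union of subgraphs $\cH_k$, each with components of bounded size, such that $\cH\setminus\cH_k$ has measure at most $2^{-k}$. For $x\in X_s$, let $\ell(x,s)\leq\infty$ be the least $k$ with $\{x,sx\}\in\cH_k$. These functions have finite entropy. Fix a generating partition $P$ of finite entropy for which they and the sets $X_s$ are measurable. Let
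$$Z=\{(x,s)\in X\times S:\{x,sx\}\in\cT\setminus\cH\},\qquad \iota(x,s)=(sx,s^{-1}),$$
and let $Z^+$ be the part where $s\in S^+$. For the product of $\mu$ and counting measure, $Z$ has mass $c=2(C-1)$. Let $\lambda$ be the normalized measure.

Let $C_k(x)$ be the finite set of $g\in\Gamma$ such that $gx$ is in the $\cH_k$-component of $x$. Let $P_k(x)$ record $C_k(x)$ and the values $P(gx)$, $g\in C_k(x)$. The partitions $P_k$ increase and have finite entropy. An element $g\in C_k(x)$ maps the atom of $x$ onto the atom of $gx$. These two atoms differ if $g\neq1$, because $C_k(gx)=C_k(x)g^{-1}$ and $\Gamma$ is torsion-free.

Let $\cA$ be the $\sigma$-algebra on $Z$ generated by the partitions $\bar P_k(x,s)=(P_k(x),s)$, and let $\tau(x,s)=s$. Let $\cE$ be the relation on $Z$ of lying over the same $\cH$-component. It is ergodic, with infinite classes. By the preceding paragraph, $\cE$ descends to a hyperfinite p.m.p. relation on the factor defined by $\cA$, and the factor map is bijective on classes. In particular $\cA$ is diffuse. Choose a transformation generating the factor relation [Dy59], and lift it to a generator $T$ of $\cE$. Then $T(x,s)=(gx,t)$, with $(g,t)$ an $\cA$-measurable function of $(x,s)$. We obtain a system with a chart $(\cA,\tau)$, and $T$ and $\iota$ generate $\cR^c$.

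This chart is generating. Indeed, let $\cA^*\supset\cA$ be invariant under $T$ and $\iota$. Given a word in $S$, consider the function of $(x,s)$ that tells whether the path from $x$ spelled by this word lies in $\cT$ and, if so, gives the value of $P$ at its end. We show by induction on the length that this function is $\cA^*$-measurable. As long as the path stays in $\cH$, everything is $\cA$-measurable. If it first leaves $\cH$ through an edge of $\cT$, that edge is a point $z=T^m(x,s)$ of $Z$, with $m$ measurable for $\cA$, and the induction hypothesis applies at $\iota z$. Since $\cT$ spans the orbits and $P$ is generating, $\cA^*$ is the whole $\sigma$-algebra.

By Proposition~\ref{prop:iso}, it now suffices to bound (\ref{eq:total}) uniformly over the descendants $(\tilde\cA,\tilde\tau)$. We will then have $\cR^c\simeq\cB^2$.

\smallskip
{\it Step 2. Partitions of $X$ attached to a descendant.} There is a finite partition $w$ of $Z$ such that $\tilde\tau$ is $\cA[w]$-measurable and
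\begin{equation}\label{eq:w}
H(w|\cA)\leq h(\tilde\tau|\cA)+1 .
\end{equation}
To get it, take $N$ large and an $\cA$-measurable Rokhlin tower of height $N$ with small remainder. By the strong form of Rokhlin's lemma, the base can be chosen independent of any given finite $\cA$-measurable partition. Choose one on whose atoms the fiberwise entropy of $\bigvee_{0\leq i<N}\tilde\tau\circ T^i$ over $\cA$ is nearly constant. Let $w$ be the $\tilde\tau$-name of length $N$ on the base, $\tilde\tau$ on the remainder, and constant elsewhere.

Let $Q_k(x)$ record $P_k(x)$ together with the values $w(gx,t)$, for $g\in C_k(x)$ and $(gx,t)\in Z$. These are increasing generating partitions of finite entropy. The function $i_k(x)=-\log\mu(Q_k(x))$ is constant on $\cH_k$-components. The functions $(x,s)\mapsto(Q_k(x),s)$ generate a $T$-invariant $\sigma$-algebra containing $\cA$ and $w$, so $\tilde\tau$ is measurable for it.

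On $X_s$, define $\xi_s(x)$ to be $Q_k(x)$ if $\ell(x,s)\leq k$, to be $\tilde\tau(x,s)$ if $\ell(x,s)=\infty$, and to be a new symbol otherwise. With $H_s(\xi|Q)=H_s(\xi\vee Q)-H_s(Q)$, the usual inequality for mutual information reads
$$I_s(Q_k)\geq H_s(\xi_s)-H_s(\xi_s|Q_k)-H_s(\xi_s|Q_k\circ s).$$
The last two terms tend to $0$ as $k\to\infty$. To see this, note that each of $Q_k(x)$ and $Q_k(sx)$ determines $\ell(x,s)$. When $\ell(x,s)\leq k$ they determine each other. When $\ell(x,s)=\infty$ we use martingale convergence and the fact that $\tilde\tau(sx,s^{-1})$ determines $\tilde\tau(x,s)$.

Writing $\deg_k$ for the degree in $\cH_k$, we have
$$\sum_{s\in S}H_s(\xi_s)\geq\int i_k\deg_k\,d\mu+c\,\big(H(\tilde\tau)-\log c\big).$$
It follows that
\begin{equation}\label{eq:F}
F_\cT(Q_k)\leq\int i_k\,\big(1-\tfrac12\deg_k\big)\,d\mu-\frac c2\big(H(\tilde\tau)-\log c\big)+o(1).
\end{equation}

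\smallskip
{\it Step 3. The integral in (\ref{eq:F}).} Enumerate the atoms of $Q_k$, and select in each $\cH_k$-component the point whose atom comes first. The selected points form a union $Y$ of atoms. The sum of $1-\frac12\deg$ over a finite tree is $1$. So the integral equals $-\sum_{q\subset Y}\mu(q)\log\mu(q)$, where $q$ runs over atoms of $Q_k$. For $x\in q$ put
$$p(q)=\prod_y\mu(P(y))\ \prod_z\lambda\big(w(z)\,\big|\,\bar P_k(z)\big),$$
where $y$ runs over the $\cH_k$-component of $x$, and $z$ over the points of $Z$ above it. This number depends only on $q$.

We claim that $\sum_qp(q)\leq1$. Summing first over the values of $w$ removes the second product. Next, the component can be explored from $x$ by a fixed rule, since $P(y)$ tells which edges at $y$ are in $\cH_k$. The strings of $P$-values read in this way form a prefix-free set, which proves the claim.

Since $\log r\leq r$, we get $\sum_{q\subset Y}\mu(q)\log(p(q)/\mu(q))\leq1$. Hence
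$$-\sum_{q\subset Y}\mu(q)\log\mu(q)\leq1-\sum_{q\subset Y}\mu(q)\log p(q)=1+H(P)+c\,H(w|\bar P_k).$$
Let $\beta$ be a lower bound for $F_\cT$. Letting $k\to\infty$ in (\ref{eq:F}) and using (\ref{eq:w}), we obtain
$$\tfrac12H(\tilde\tau)-h(\tilde\tau|\cA)\leq\frac{1+H(P)-\beta}{c}+1+\tfrac12\log c .$$
The right side does not depend on the descendant. \qed

The next statement contains the Theorem, since the shift on $\{0,1\}^{\F_n}$ has $f=\log2$.

\begin{corollary}\label{cor:main}
Let $\cR$ be the orbit relation of a free ergodic p.m.p. action of $\F_n$, $2\leq n<\infty$, with finite $f$-invariant. Then $\cR\simeq\cB^{1/(n-1)}$. Two such actions are thus OE when the ranks are equal, and stably OE in all cases.
\end{corollary}

\proof Apply Proposition~\ref{prop:defect} to the standard treeing, using (\ref{eq:bowen}). \qed

Recall that an action is {\it weakly contained} in another if the joint law of any finitely many translates of a finite partition of the first can be approximated using a partition of the second.

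\begin{corollary}\label{cor:examples}
Consider a free ergodic p.m.p. action of $\F_n$, $2\leq n<\infty$, with a generating partition of finite entropy. If it is weakly contained in an action with finite $f$-invariant, then it is OE to the Bernoulli shift. This applies in particular when it is:

$1^\circ$. a factor of a Bernoulli shift with arbitrary base, or weakly contained in one;

$2^\circ$. a factor of a Markov chain over $\F_n$ with finitely many states.
\end{corollary}

\proof Let the containing action have a generating partition $P$ of finite entropy and invariant $f_0$. Each of its finite partitions $Q$ satisfies
$$F(Q)\geq F(Q\vee P)-H(P)\geq f_0-H(P).$$
By continuity, this bound passes to the finite partitions of the given action, and then to its partitions of finite entropy. So its $f$-invariant is finite. For $1^\circ$, every Bernoulli shift is weakly contained in the one with base $\{0,1\}$ [AW13]. For $2^\circ$, a Markov chain with state partition $P$ has $f=F(P)$ [Bo10c]. \qed

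A non-trivial factor of a Bernoulli shift of $\F_n$ is mixing, hence free and ergodic. So $1^\circ$ covers every non-constant finite-valued factor of an i.i.d. process.

\begin{corollary}\label{cor:factors}
For every action as in Corollary~\ref{cor:main}, the II$_1$ factor $L^\infty(X)\rtimes\F_n$ is isomorphic to $L(\Z/2\Z\wr\F_n)$. Every ergodic subrelation of its orbit relation is hyperfinite or strongly ergodic. The action does not have the relative property $({\rm T})$ of {\rm [Po06]}, so it is not OE to any of the rigid actions of {\rm [GP05]}.
\end{corollary}

\proof These properties are OE invariants [FM77], and they hold for the shift on $\{0,1\}^{\F_n}$. The first follows from the Fourier transform, and the second is proved in [CI10]. For the third, resampling each coordinate with a small probability gives invariant couplings that tend to the diagonal coupling and give no mass to the diagonal. This excludes rigidity by [Io10, Theorem 0.3]. \qed

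\begin{center} $\S $3. \end{center}

Proposition~\ref{prop:defect} also compares actions of different groups. For $g\geq2$, let $\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid\prod_i[a_i,b_i]\rangle$.

\begin{proposition}\label{prop:surface}
Let a free ergodic p.m.p. action of $\Gamma_g$ have a generating partition of finite entropy and be weakly contained in a Bernoulli shift. Then it is OE to the Bernoulli shift of $\F_{2g-1}$.
\end{proposition}

\begin{corollary}
The non-trivial Bernoulli shifts of $\Gamma_g$ with finite base entropy are OE to those of $\F_{2g-1}$. In particular,
$$L(\Z/2\Z\wr\Gamma_g)\simeq L(\Z/2\Z\wr\F_{2g-1}).$$
\end{corollary}

\proof Only the Proposition needs an argument. Let $S^+$ consist of the $2g$ standard generators. Each orbit carries a copy of the planar Cayley complex, with one face and $2g$ edges per vertex. By [CGMT21], the dual graph has a measurable spanning subforest with one-ended components, and the edges not crossed by this forest form a treeing $\cT$ of the orbit relation. The set $\cD$ of crossed edges has measure $1$, so $\cT$ has cost $2g-1$.

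By Proposition~\ref{prop:defect} and Corollary~\ref{cor:main}, it is enough to bound $F_\cT$ from below. By continuity we need only consider finite partitions $Q$. We do this by counting coverings of the surface. We use three facts about the set $\Omega_N$ of homomorphisms $\sigma:\Gamma_g\to{\rm Sym}(N)$, with the uniform measure:

\smallskip
(i) $|\Omega_N|=(N!)^{2g-1}\sum_\chi\chi(1)^{2-2g}\geq(N!)^{2g-1}$, where $\chi$ runs over the irreducible characters (Hurwitz's formula, see [LS04]);

(ii) $\sigma$ is transitive with probability tending to $1$ [LS04];

(iii) for $\gamma\neq1$, the expected number of fixed points of $\sigma(\gamma)$ is bounded as $N\to\infty$ [MP23].

\smallskip
Fix $Q$ and $\eta>0$. Choose $\cD_0\subset\cD$ of measure greater than $1-\eta$ whose dual components have bounded size. Let $R$ be the finite partition that records $Q(x)$ and the edges of $\cD_0$ at $x$. Let $r$ be much larger than the diameters of these components.

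The action is weakly contained in $\{0,1\}^{\Gamma_g}$ [AW13]. So the law of the $R$-name over the ball of radius $r$ is approximated, as closely as we like, by that of a function of finitely many independent bits. Apply the same local rule to independent bits on $\{1,\dots,N\}$, using $\sigma$. By (ii), (iii) and Chebyshev's inequality, for large $N$ at least half of the $\sigma\in\Omega_N$ have the following properties. They are transitive, most of their $r$-balls are copies of the $r$-ball of $\Gamma_g$, and they admit an $R$-labeling whose empirical law of $r$-names is close to the true one.

Fix such a $\sigma$ and such a labeling. For $s\in S^+$, mark the edge $(i,\sigma(s)i)$ if the label of $i$ assigns it to $\cD_0$ and the $r$-ball at $i$ is a copy of a labeled ball occurring in $X$. In the covering surface defined by $\sigma$, the marked edges are dual to a forest. If the approximation is close enough, there are at least $(1-2\eta)N$ of them. The dual graph is connected and has $N$ vertices. So we can complete this forest to a spanning tree by marking at most $2\eta N$ more edges.

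The unmarked edges define partial bijections $\sigma_s$, $s\in S^+$, with exactly $(2g-1)N+1$ edges in all. The empirical law of the $Q$-labels, and that of the pairs of $Q$-labels along each $\sigma_s$, differ by $O(\eta)$ from the measures that enter $F_\cT(Q)$.

The partial bijections determine $\sigma$. Indeed, a leaf of the dual tree is a face whose boundary has only one marked side. The defining relation forces that edge in any homomorphism extending the $\sigma_s$. We remove the leaf and continue.

We now count the $Q$-labelings and partial bijections with given empirical laws. Let $\hat H$ and $\hat I_s$ be the corresponding values of $H(Q)$ and $I_s(Q)$, each point having mass $1/N$. There are at most $e^{N\hat H}$ labelings. For each $s$ there are at most $4^N$ choices for the domain and range of $\sigma_s$. Suppose that $\sigma_s$ has $e_s$ edges, of which $N_{qq'}$ go from label $q$ to label $q'$. By Stirling's formula, the number of choices left for $\sigma_s$ is at most
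$$\frac{\prod_q(\sum_{q'}N_{qq'})!\ \prod_{q'}(\sum_qN_{qq'})!}{\prod_{q,q'}N_{qq'}!}\leq N^{e_s}\,e^{-N\hat I_s+O(\log N)}.$$
There are only polynomially many empirical laws. Comparing with (i), we get
$$\tfrac12(N/e)^{(2g-1)N}\leq4^{2gN}\,N^{(2g-1)N+1}\,e^{N(F_\cT(Q)+\zeta(\eta))+O(\log N)},$$
where $\zeta(\eta)\to0$ as $\eta\to0$. Let $N\to\infty$ and then $\eta\to0$. This gives
$$F_\cT(Q)\geq-(2g-1)-2g\log4,$$
a bound independent of $Q$. \qed

\noindent{\bf Final Remarks}. $1^\circ$. Seward [Se16] proved that in an action with finite $f$-invariant almost every stabilizer is trivial or of finite index. So in the Theorem freeness can be replaced by the assumption that the measure has no atoms.

$2^\circ$. The Theorem characterizes the Bernoulli class as the only OE class of free ergodic actions of $\F_n$ that contains an action with finite $f$-invariant. That class also contains actions with $f=-\infty$. Indeed, by Dye's theorem we can replace $s_1$ with an irrational rotation having the same orbits. By [Se16], finiteness of $f$ would force $s_1$ to have infinite entropy.

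$3^\circ$. Proposition~\ref{prop:iso} puts no restriction on the entropy of $\cA$, but Proposition~\ref{prop:defect} uses a generating partition of finite entropy. Our argument therefore leaves the following question open. {\it Is a factor of a Bernoulli shift of $\F_n$ that has no such partition still orbit equivalent to the Bernoulli shift?}

\end{document}
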